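\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Mixing and cutoff for arbitrary schedules of lazy transpositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study shuffles of $n$ cards that visit a prescribed sequence of pairs of positions and swap each pair with probability $1/2$. We prove that, for every such sequence, the whole deck is mixed after a universal number of time intervals, each of which mixes a single card to precision $1/n$. We also prove that every systematic scan of a box or torus of fixed dimension exhibits cutoff, at a time determined by one card.
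\end{abstract}

\section{Introduction}

Does a shuffle that randomizes each card separately also randomize the deck? For shuffles that follow a deterministic plan, this question has been answered one model at a time. In this paper we answer it for every plan made of transpositions and fair coins, and we show that on lattices the method is precise enough to give cutoff.

A \emph{schedule} is a sequence of pairs $\{x_t,y_t\}$, $t=1,2,\ldots$, of distinct positions in $[n]$. At step $t$ we toss a fair coin, and on heads we exchange the cards at $x_t$ and $y_t$. Fixed rearrangements between the steps may be allowed, since they only rename the positions. Let $\sigma_t(x)$ be the position at time $t$ of the card that started at $x$, let $\nu_t$ be the law of $\sigma_t$, and let $\mu$ be the uniform measure on $S_n$. The distance
\[
\|\nu_t-\mu\|_{T.V.}=\frac12\sum_{\sigma\in S_n}|\nu_t(\sigma)-\mu(\sigma)|
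\]
is non-increasing in $t$, and $t_{mix}(\varepsilon)$ is the first time at which it is at most $\varepsilon$.

A single card is described by $n\times n$ matrices. Let $A_t$ be the matrix that replaces the coordinates $x_t$ and $y_t$ of a vector by their average. Then $P_{s,t}=A_{s+1}\cdots A_t$ is the transition matrix of one card from time $s$ to time $t$. Let $\Pi$ be the matrix with all entries $1/n$, and let $\|\cdot\|$ denote the Euclidean norm or the corresponding operator norm. We call $(s,t]$ a \emph{round} if
\[
\|P_{s,t}-\Pi\|\le 1/n .
\]
Our main result makes no assumption on the geometry, periodicity or reversibility of the schedule.

\begin{theorem}\label{main}
There is a universal constant $C_0$ such that, for every $n\ge2$ and every schedule, if $(0,T]$ contains $C_0$ disjoint rounds, then
\[
\|\nu_T-\mu\|_{T.V.}\le 1/n .
\]
\end{theorem}

Next, let $G$ be the box $[L]^d$ or the torus $\mathbb Z_L^d$, with $n=L^d$ vertices. A \emph{systematic scan} of $G$ lists the edges in some order and repeats this list forever. Each pass through the list is a \emph{sweep}. Let $P$ be the transition matrix of one card over one sweep, and let $e^{-\gamma}$ be the spectral radius of $P-\Pi$. We will see that $\gamma$ is always of order $L^{-2}$.

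\begin{theorem}\label{cutoff}
Fix $d\ge1$ and $\varepsilon\in(0,1)$, and measure time in sweeps. Uniformly over all systematic scans of $G$, as $L\to\infty$,
\begin{enumerate}
\item[\textnormal{(a)}] $t_{mix}(1-\varepsilon)\ge \frac1{2\gamma}\log n-\frac1{2\gamma}\log\frac{C}{\varepsilon}$, where $C$ depends only on $d$;
\item[\textnormal{(b)}] $t_{mix}(\varepsilon)\le(1+o(1))\frac1{2\gamma}\log n$.
\end{enumerate}
\end{theorem}

Thus every systematic scan exhibits cutoff. Nam and Nestoridi \cite{NN} proved cutoff for the cyclic adjacent transposition shuffle, which scans a path in a direction chosen at random for each sweep. They conjectured that the one-directional scan has cutoff at the same time, $\frac{n^3}{2\pi^2}\log n$ steps. This is a case of Theorem \ref{cutoff}; see \S\ref{secapp}. Their upper bound, like that of Lacoin \cite{Lacoin} for random adjacent transpositions, uses a monotone coupling that is specific to the path.

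Other time-inhomogeneous shuffles were analyzed by Mossel, Peres and Sinclair \cite{MPS} and by Morris, Ning and Peres \cite{MNP}. Saloff-Coste and Z\'u\~niga \cite{SZ} developed a general method based on singular values. Angel and Holroyd \cite{AH} asked how many lazy transpositions are needed for exact uniformity, and Czumaj \cite{Cz} studied approximate uniformity for switching networks. The best known deterministic schedule is the Thorp shuffle. For $n$ a power of two, the bound $O(\log^3 n)$ of Morris \cite{M13} was recently improved to the optimal $O(\log n)$ in \cite{OAI}. We know of no earlier bound of the form of Theorem \ref{main} for general schedules.

For pairs chosen by independent Poisson clocks, the corresponding statement is a conjecture of Oliveira \cite{Ol}. Partial results are due to Alon and Kozma \cite{AK} and to Hermon and Pymar \cite{HP}, and Alon \cite{Alon} recently reduced it to a spectral conjecture. In the same setting, Defant \cite{Def} proved cutoff for the deck on a cycle, and Hermon, Kozma and Salez \cite{HKS} proved it for the exclusion process on tori and more general graphs. These works concern a fixed reversible generator, which a general schedule does not have. The optimal order for the Thorp shuffle and the bound conjectured by Oliveira are both special cases of Theorem \ref{main}.

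We have not tried to optimize $C_0$. We do not know whether Theorem \ref{main} holds for coins of arbitrary bias, and Theorem \ref{cutoff} does not determine the cutoff window.

\subsection{Proof outline}

We follow one card conditionally on the trajectories of many others. This idea goes back to Morris \cite{M06} and to Morris, Rogaway and Stegers \cite{MRS}, and a random exposure of cards is also used in \cite{Def}. The difficulty is that the exposed cards form an environment with memory: the same few cards may meet ours again and again and keep its conditional law from spreading. We rely on two observations.
\begin{enumerate}
\item[(i)] If only a few cards are exposed, an explicit quadratic supermartingale shows that they hardly affect the mixing of one card.
\item[(ii)] If each card is exposed independently with probability $1-\theta$, then the mean squared distance of the conditional law from uniform satisfies an exact renewal identity. Each renewal fixes one more exposed card and costs a factor $1-\theta$.
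\end{enumerate}
By (ii), only a few exposed cards ever need to be tracked, so (i) applies. A fractional power of the supermartingale is then a supersolution of the renewal identity. This shows that all but a fraction $\theta$ of the cards are jointly mixed, and Fourier analysis takes care of the rest.

\subsection{Organization of the paper}

In \S\ref{secF} we show how to pass from large parts of the deck to the whole deck. The lower bound is proved in \S\ref{seclow}. Section \ref{secone} contains the main argument, namely observations (i) and (ii) and the resulting decay estimate. The upper bounds follow in \S\ref{secup}, and \S\ref{secapp} gives applications. Two lemmas that are needed only for Theorem \ref{cutoff} are proved in the Appendix.

\section{From partial decks to the whole deck}\label{secF}

For a partition $\lambda$ of $n$, let $\pi_\lambda$ be the corresponding irreducible unitary representation of $S_n$, and let $d_\lambda$ be its dimension. For a measure $\nu$, write $\widehat\nu(\lambda)=\sum_\sigma\nu(\sigma)\pi_\lambda(\sigma)$. If $\nu$ has mass $1-\eta$, then Cauchy--Schwarz and Plancherel's formula give
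\begin{equation}\label{planch}
\|\nu-\mu\|_1^2\le\eta^2+\sum_{\lambda\ne(n)}d_\lambda\|\widehat\nu(\lambda)\|_{\HS}^2 .
\end{equation}
We also use a theorem of Liebeck and Shalev \cite{LS}: for each fixed $s>0$,
\begin{equation}\label{zeta}
\sum_{\lambda\vdash m:\ d_\lambda>1}d_\lambda^{-s}=O(m^{-s}).
\end{equation}
We claim no priority for the following lemma; we believe that reductions of this kind also appear in the work on the Thorp shuffle \cite{OAI}.

\begin{lemma}\label{lift}
Let $\nu$ be a probability measure on $S_n$, and let $B_1,\ldots,B_q$ be a partition of $[n]$. Let $\eta_j$ be the total variation distance between the laws of $(\sigma(x))_{x\notin B_j}$ under $\nu$ and under $\mu$. Then there is a measure $0\le\nu'\le\nu$ of mass at least $1-2\sum_j\eta_j$ such that, with a universal constant $C$,
\begin{equation}\label{fourier}
d_\lambda\|\widehat{\nu'}(\lambda)\|_{\HS}^2\le Cq\,d_\lambda^{3/q}\qquad\text{for all }\lambda .
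\end{equation}
\end{lemma}

\begin{proof}
Let $H_j$ be the group of permutations of $B_j$. The coset $\sigma H_j$ records the values of $\sigma$ outside $B_j$. For each $j$, delete the cosets with $\nu(\sigma H_j)>2\mu(\sigma H_j)$; their total mass is at most $2\eta_j$. Let $\nu'$ be what remains.

Let $\zeta$ be an irreducible representation of $H_j$, and let $E_{j,\zeta}$ be the projection onto its isotypic component in $\pi_\lambda$. For each $\sigma$, the function $\varph(h)=n!\,\nu'(\sigma h)$ on $H_j$ is nonnegative with mean at most $2$. The squared $L^2$ norm of its $\zeta$-isotypic part is therefore
\[
d_\zeta\Big\|\frac1{|H_j|}\sum_{h}\varphi(h)\zeta(h)\Big\|_{\HS}^2\le4d_\zeta^2 .
\]
Averaging over the cosets and applying Plancherel's formula on $S_n$, we get
\[
\sum_\lambda d_\lambda\|\widehat{\nu'}(\lambda)E_{j,\zeta}\|_{\HS}^2\le4d_\zeta^2 .
\]

Now fix $\lambda$ and set $D=d_\lambda^{1/q}$. Every irreducible component $\zeta_1\otimes\cdots\otimes\zeta_q$ of the restriction of $\pi_\lambda$ to $H_1\times\cdots\times H_q$ has dimension at most $d_\lambda$. Hence $d_{\zeta_j}\le D$ for some $j$, and so $I\preceq\sum_j\sum_{\zeta:\,d_\zeta\le D}E_{j,\zeta}$. It follows that
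\[
d_\lambda\|\widehat{\nu'}(\lambda)\|_{\HS}^2\le4\sum_j\sum_{\zeta:\,d_\zeta\le D}d_\zeta^2\le4D^3\sum_j\sum_\zeta d_\zeta^{-1}.
\]
The last sum over $\zeta$ is bounded, by \eqref{zeta}.
\end{proof}

\section{The lower bound}\label{seclow}

We use a linear statistic, as in Wilson's method \cite{Wilson}. Its variance is controlled by the classical negative correlations of symmetric exclusion \cite{Lig}, which hold for any schedule.

\begin{lemma}\label{lower}
For any schedule and any $f\in\mathbb R^n$ with zero sum and $P_{0,t}f\ne0$,
\[
\|\nu_t-\mu\|_{T.V.}\ge1-\frac{16\|f\|^2}{\|P_{0,t}f\|_1^2}.
\]
\end{lemma}

\begin{proof}
Let $I=\{x:P_{0,t}f(x)>0\}$ and $I_s=\sigma_s(I)$. For $x\ne y$ we have
\[
\PP(x,y\in I_s)\le\PP(x\in I_s)\,\PP(y\in I_s),
\]
by induction on $s$. Indeed, a step at $\{x,y\}$ leaves the left side unchanged and does not decrease the right side, while a step involving exactly one of $x,y$ averages two such inequalities.

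The statistic $\sum_{x\in I}f(\sigma_t(x))$ has mean $\frac12\|P_{0,t}f\|_1$. Splitting $f$ into its positive and negative parts shows that its variance is at most $\frac12\|f\|^2$. Under $\mu$ it has mean zero and satisfies the same variance bound. Chebyshev's inequality at the threshold $\frac14\|P_{0,t}f\|_1$ concludes the proof.
\end{proof}

The facts that we need about one card under a scan are collected in the next lemma, whose proof is postponed to \S\ref{appscan}.

\begin{lemma}\label{scan}
In the setting of Theorem \ref{cutoff}, the following hold for large $L$, with positive constants that do not depend on $L$ or on the scan.
\begin{enumerate}
\item[\textnormal{(a)}] For $1\le t\le L^2$, each row and each column of $P^t$ has squared norm at most $Ct^{-d/2}$.
\item[\textnormal{(b)}] $c\le\gamma L^2\le C$.
\item[\textnormal{(c)}] For each $\delta\in(0,1)$ and all $t\ge0$, we have $\|P^t-\Pi\|\le C_\delta e^{-(1-\delta)\gamma t}$.
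\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cutoff}, part (a)]
Let $\phi$ be a complex eigenvector of $P$ with zero sum and an eigenvalue of modulus $e^{-\gamma}$. By Lemma \ref{scan},
\[
\|\phi\|=e^{\gamma L^2}\|P^{L^2}\phi\|\le Cn^{-1/2}\|\phi\|_1 .
\]
For each $t$, either the real or the imaginary part $f$ of $\phi$ satisfies
\[
\|P^tf\|_1\ge\tfrac12e^{-\gamma t}\|\phi\|_1\ge c\sqrt n\,e^{-\gamma t}\|f\| .
\]
By Lemma \ref{lower}, the distance after $t$ sweeps is at least $1-Ce^{2\gamma t}/n$.
\end{proof}

\section{Following one card}\label{secone}

Throughout this section we fix an arbitrary schedule and a final time $T$. Vectors are row vectors, and $\tau_t$ denotes the transposition of $x_t$ and $y_t$, acting on vectors and on sets.

\subsection{The conditioned flow}

Start at a time $s$ from a set $R_s=R\subset[n]$ and a vector $\psi_s=\psi$ that vanishes on $R$. Call step $t>s$ \emph{free} if $x_t,y_t\notin R_{t-1}$. The \emph{conditioned flow} $(\psi_t,R_t)$ is defined as follows.
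\begin{itemize}
\item At a free step, $\psi_t=\psi_{t-1}A_t$ and $R_t=R_{t-1}$.
\item At any other step, we apply $\tau_t$ to both $\psi_{t-1}$ and $R_{t-1}$ if the coin shows heads, and we do nothing otherwise.
\end{itemize}
The trajectories of the cards that start in $R$ reveal exactly the coins of the steps that are not free. Thus, if $\psi=\delta_x$, then $\psi_t$ is the conditional law of the card that starts at $x$, given these trajectories.

The flow is linear in $\psi$, preserves the sum of its entries, and carries $\one_{R^c}$ to $\one_{R_t^c}$. Let
\[
V(\psi,R)=\min_{c\in\mathbb R}\|\psi-c\one_{R^c}\|^2,\qquad
D_t=\tfrac12\big(\psi_{t-1}(x_t)-\psi_{t-1}(y_t)\big)^2\,\one_{\{t\text{ is free}\}} .
\]
At step $t$, both $\|\psi\|^2$ and $V$ decrease by exactly $D_t$.

Given a time $u\le T$, define for $t\le u$ the nonnegative matrix $G_t=P_{t,u}P_{t,u}^{*}$ and the potential
\begin{equation}\label{Wdef}
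W_t(\psi,R)=\sum_{x,y}\psi(x)\psi(y)G_t(x,y)+\sum_x\sum_{b\in R}\psi(x)^2G_t(x,b).
\end{equation}
Since $\psi$ vanishes on $R$, we have $W_u(\psi,R)=\|\psi\|^2$. The next lemma is observation (i).

\begin{lemma}\label{super}
The process $W_t(\psi_t,R_t)$, $s\le t\le u$, is a nonnegative supermartingale.
\end{lemma}

\begin{proof}
Write $W_t(\psi_t,R_t)=\|X_t\|^2+\langle Y_t,Z_t\rangle$, where
\[
X_t=\psi_tP_{t,u},\qquad Y_t=\psi_t^2P_{t,u}\ge0,\qquad Z_t=\one_{R_t}P_{t,u}\ge0,
\]
and $\psi_t^2$ is the entrywise square. Let $h_x$ be row $x$ of $P_{t,u}$. The matrix $P_{t-1,u}$ has the same rows, except that rows $x_t$ and $y_t$ both equal $(h_{x_t}+h_{y_t})/2$.

At a free step, $X$ and $Z$ do not change, and no entry of $Y$ increases, by convexity of the square. If both $x_t$ and $y_t$ lie in $R_{t-1}$, nothing changes. Suppose finally that $x_t\notin R_{t-1}$ and $y_t\in R_{t-1}$, the other case being symmetric. Put $p=\psi_{t-1}(x_t)$ and $g=(h_{x_t}-h_{y_t})/2$. Then $(X,Y,Z)$ changes by $\pm(pg,\,p^2g,\,-g)$, with a fair sign. The expected change of $W$ is $p^2\|g\|^2-p^2\|g\|^2=0$.
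\end{proof}

Call $(s,u]$ a \emph{$(\rho,K)$-window} if $\|P_{s,u}-\Pi\|\le\rho$ and every row of $P_{s,u}$ has squared norm at most $K/n$. A round is a $(1/n,2)$-window. An interval that contains a $(\rho,K)$-window is itself one.

\begin{corollary}\label{few}
If $(s,u]$ is a $(\rho,K)$-window, then
\[
W_s(\delta_x,R)\le\frac{K(|R|+1)}n,\qquad
\E V(\psi_u,R_u)\le\Big(\rho^2+\frac{K|R|}n\Big)V(\psi,R).
\]
\end{corollary}

\begin{proof}
By Cauchy--Schwarz, all entries of $G_s$ are at most $K/n$. This gives the first bound. For the second, subtract a multiple of $\one_{R^c}$ so that $\psi$ has zero sum. The first term of \eqref{Wdef} is then $\|\psi P_{s,u}\|^2\le\rho^2\|\psi\|^2$, and Lemma \ref{super} applies.
\end{proof}

\subsection{A renewal identity}

Fix $\theta\in(0,1]$. Let $U_s(\psi,S)=\E V(\psi_T,S_T)$ for the conditioned flow started from $(\psi,S)$ at time $s$. For each $S$, this is a nonnegative quadratic form in $\psi$. For $\psi$ vanishing on $R$, define
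\[
\Phi_s(\psi,R)=\E\,U_s(\psi\one_{S^c},S),
\]
where the random set $S$ contains $R$ and contains each other position independently with probability $1-\theta$. Note that
\begin{equation}\label{triv}
\Phi_s(\psi,R)\le\|\psi\|^2,\qquad\Phi_T(\psi,R)\le V(\psi,R).
\end{equation}
The next lemma is observation (ii). The flow that appears in it is conditioned only on $R$, and not on the much larger set $S$.

\begin{lemma}\label{renew}
Let $(\psi_t,R_t)$ be the conditioned flow started from $(\psi,R)$ at time $s$. Then
\[
\Phi_s(\psi,R)=\E\,\Phi_T(\psi_T,R_T)+(1-\theta)\,\E\sum_{t}D_t\,
\frac{\Phi_t(\delta_{x_t},R_t\cup\{y_t\})+\Phi_t(\delta_{y_t},R_t\cup\{x_t\})}2 ,
\]
where the sum is over the free steps $t\in(s,T]$.
\end{lemma}

\begin{proof}
It suffices to treat one step $t$ and iterate. Write $x,y,\tau$ for $x_t,y_t,\tau_t$. If $\{x,y\}$ meets $R$, then it meets $S$, and so
\[
\Phi_{t-1}(\psi,R)=\tfrac12\Phi_t(\psi,R)+\tfrac12\Phi_t(\tau\psi,\tau R).
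\]
Suppose that $x,y\notin R$, and put $\bar\psi=\psi A_t$ and $\nabla=\psi(x)-\psi(y)$. If $S$ contains both or neither of $x,y$, then $U_{t-1}(\psi\one_{S^c},S)=U_t(\bar\psi\one_{S^c},S)$. Let $\mathcal O$ be the event that $S$ contains exactly one of them. Since $\mathcal O$ and the law of $S$ are invariant under $\tau$,
\[
\E\big[U_{t-1}(\psi\one_{S^c},S);\mathcal O\big]
=\tfrac12\,\E\big[U_t(\psi\one_{S^c},S)+U_t((\tau\psi)\one_{S^c},S);\mathcal O\big].
\]
If $x\notin S$ and $y\in S$, the two vectors on the right are $\bar\psi\one_{S^c}\pm\frac12\nabla\delta_x$. By the parallelogram law, the average of the two terms is
\[
U_t(\bar\psi\one_{S^c},S)+\tfrac14\nabla^2\,U_t(\delta_x,S).
\]
Moreover, $\E[U_t(\delta_x\one_{S^c},S);\,y\in S]=(1-\theta)\Phi_t(\delta_x,R\cup\{y\})$. Adding the symmetric case, we obtain
\[
\Phi_{t-1}(\psi,R)=\Phi_t(\bar\psi,R)+(1-\theta)\frac{\nabla^2}4\big[\Phi_t(\delta_x,R\cup\{y\})+\Phi_t(\delta_y,R\cup\{x\})\big].\qedhere
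\]
\end{proof}

\subsection{The decay estimate}

We first compare the potential after a renewal with the initial potential.

\begin{lemma}\label{restart}
Let $0<a<1/2$ and $s\le u$, and start the conditioned flow from $(\delta_x,R)$ at time $s$. Then, summing over the free steps $t\in(s,u]$,
\[
\E\sum_tD_t\,\frac{W_t(\delta_{x_t},R_t\cup\{y_t\})^a+W_t(\delta_{y_t},R_t\cup\{x_t\})^a}2
\le\frac{W_s(\delta_x,R)^a}{(1-a)^2(1-2a)} .
\]
\end{lemma}

\begin{proof}
Consider a free step with $D_t>0$, and let $m_t=\psi_t(x_t)=\psi_t(y_t)>0$. Since $\psi_t\ge0$, all terms of \eqref{Wdef} are nonnegative. Keeping only some of them gives
\[
W_t(\psi_t,R_t)\ge m_t^2\Big(G_t(x_t,x_t)+G_t(x_t,y_t)+\sum_{b\in R_t}G_t(x_t,b)\Big)
=m_t^2\,W_t(\delta_{x_t},R_t\cup\{y_t\}),
\]
and the same holds with $x_t$ and $y_t$ exchanged. The sum in the statement is therefore at most
\[
\Big(\sum_tD_t\,m_t^{-2a}\Big)\max_{s\le t\le u}W_t(\psi_t,R_t)^a .
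\]

Let $p=2-2a\in(1,2)$. The two entries averaged at step $t$ have the form $m_t(1\pm v)$ with $|v|\le1$, and $D_t=2m_t^2v^2$. The binomial series gives $(1+v)^p+(1-v)^p-2\ge p(p-1)v^2$. Hence
\[
D_t\,m_t^{-2a}\le\frac{\|\psi_{t-1}\|_p^p-\|\psi_t\|_p^p}{(1-a)(1-2a)} .
\]
The other steps do not change $\|\psi\|_p$. So the sum telescopes and is at most $1/((1-a)(1-2a))$. Finally, Lemma \ref{super} and the maximal inequality show that the maximum has expectation at most $W_s(\delta_x,R)^a/(1-a)$.
\end{proof}

\begin{proposition}\label{decay}
For every $\theta_0\in(0,1)$ there is $a\in(0,1/4)$ with the following property. Fix $J\ge2$ and $K\ge1$, and suppose that $(0,T]$ is the union of $J$ consecutive $(\rho,K)$-windows. Set
\[
M=\lceil\log^2n\rceil,\qquad\kappa=KM/n,\qquad r=\max\{\rho^2+\kappa,\ \kappa^{a/4}\},
\]
and assume $r\le1$. Then for $n\ge n_0(\theta_0,J)$, all $\theta\in[\theta_0,1]$ and all $x\in[n]$,
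\[
\Phi_0(\delta_x,\emptyset)\le C(\theta_0,J)\,\big(r^{2J-2}+\kappa\,r^{J-4}\big).
\]
\end{proposition}

\begin{proof}
Let $w=1-\theta_0/2$, so that $1-\theta\le w^2$. Choose $a\in(0,1/4)$ with $(1-a)^2(1-2a)\ge\sqrt w$. Define
\[
\widetilde\Phi_s(x,R)=w^{|R|}\Phi_s(\delta_x,R),\qquad x\notin R.
\]
Lemma \ref{renew} and \eqref{triv} give, for the flow started from $(\delta_x,R)$ at time $s$,
\begin{equation}\label{rec}
\widetilde\Phi_s(x,R)\le\E V(\psi_T,R_T)+w\,\E\sum_{t>s}D_t\,
\frac{\widetilde\Phi_t(x_t,R_t\cup\{y_t\})+\widetilde\Phi_t(y_t,R_t\cup\{x_t\})}2 .
\end{equation}
Let $0=u_J<\cdots<u_0=T$ be the endpoints of the windows, so that $j$ windows remain at time $u_j$. Let $b_j$ be the maximum of $\widetilde\Phi_s(x,R)$ over all $s\le u_j$, $R$ and $x\notin R$. Then $b_j\le1$.

Fix $2\le j\le J$, and define $W$ using $u=u_{j-1}$. Set
\[
\Gamma_j=w^M+\kappa r^{j-2}+\kappa\sum_{i=0}^{j-3}r^{j-3-i}b_i,\qquad C_*=\frac1{1-\sqrt w}.
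\]
We claim that for all $s\le u_{j-1}$, all $R$ and all $x\notin R$,
\begin{equation}\label{claim}
\widetilde\Phi_s(x,R)\le C_*\big(b_{j-2}\,W_s(\delta_x,R)^a+\Gamma_j\big).
\end{equation}
We argue by backward induction on $s$. If $|R|\ge M$, the left side is at most $w^M$ and there is nothing to prove. Suppose that $|R|<M$. The interval $(s,u_{j-2}]$ contains a window, so Lemma \ref{super} and Corollary \ref{few} give
\[
\E V(\psi_{u_i},R_{u_i})\le\kappa\,r^{j-2-i}\qquad(0\le i\le j-2).
\]
We split the right side of \eqref{rec} into three parts. We use repeatedly that the sum of $D_t$ after a given time is at most the value of $V$ at that time.

\emph{The terminal term and the steps after $u_{j-2}$.} The terminal term is at most $\kappa r^{j-2}$. For $0\le i\le j-3$, the steps in $(u_{i+1},u_i]$ contribute at most $\kappa r^{j-3-i}b_i$. The total is at most $\Gamma_j$.

\emph{The steps in $(u_{j-1},u_{j-2}]$.} By Lemma \ref{super}, these contribute at most
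\[
b_{j-2}\,\E\|\psi_{u_{j-1}}\|^2\le b_{j-2}\min\{1,W_s(\delta_x,R)\}\le b_{j-2}\,W_s(\delta_x,R)^a .
\]

\emph{The steps in $(s,u_{j-1}]$.} There are none if $s=u_{j-1}$. Otherwise, we use the induction hypothesis, Lemma \ref{restart} and $\sum_tD_t\le1$. These steps contribute at most
\[
wC_*\big(w^{-1/2}\,b_{j-2}\,W_s(\delta_x,R)^a+\Gamma_j\big).
\]
Since $1+\sqrt w\,C_*=C_*$, adding the three parts proves \eqref{claim}.

For $s\le u_j$ and $|R|<M$, Corollary \ref{few} gives $W_s(\delta_x,R)\le\kappa$. Therefore
\begin{equation}\label{brec}
b_j\le C_*\big(\kappa^ab_{j-2}+\Gamma_j\big)\qquad(2\le j\le J).
\end{equation}
We deduce by induction that $b_j\le C(r^{2j-2}+\kappa r^{j-4})$, where $C$ depends only on $\theta_0$ and $j$. This is clear for $j=0,1$. Suppose that it holds for all $i<j$. Since $\kappa\le\kappa^a\le r^4$ and $b_0\le 1$, we have $b_i\le Cr^{i-1}$ for all $i<j$. Also, $w^M\le n^{-1-J}\le\kappa r^J$ for large $n$. Hence $\Gamma_j\le C\kappa r^{j-4}$, while
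\[
\kappa^ab_{j-2}\le Cr^4\big(r^{2j-6}+\kappa r^{j-6}\big).
\]
Inserting these bounds in \eqref{brec} completes the induction. Taking $j=J$ proves the proposition.
\end{proof}

\section{The upper bound}\label{secup}

\subsection{Exposing the cards in random order}

\begin{proposition}\label{expose}
Let $q\ge2$ be an integer, and suppose that $\Phi_0(\delta_x,\emptyset)\le\beta$ for all $x$ and all $\theta\in[1/q,1]$. Then there is a measure $0\le\nu'\le\nu_T$ of mass at least $1-2q^{3/2}n\sqrt\beta$ that satisfies \eqref{fourier}.
\end{proposition}

\begin{proof}
Give the cards independent uniform labels $\xi_x\in[0,1]$, independent of the shuffle. Given the labels, let $\mathcal H$ be the relative entropy of the law of $(\sigma_T(x))_{x:\,\xi_x>1/q}$ with respect to its law under $\mu$.

Expand $\mathcal H$ by the chain rule, in decreasing order of the labels. The term of card $x$ compares its conditional law, given the final positions of the cards in $S_x=\{y:\xi_y>\xi_x\}$, with the uniform law on the remaining positions. By convexity, this term can only increase if we condition on the entire trajectories of those cards. Relative entropy is at most the $\chi^2$ divergence, so the term is at most $nU_0(\delta_x,S_x)$.

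Given $\xi_x=\theta$, the set $S_x$ contains each $y\ne x$ independently with probability $1-\theta$. The conditional mean of $U_0(\delta_x,S_x)$ is thus $\Phi_0(\delta_x,\emptyset)/\theta$. Consequently,
\[
\E\mathcal H\le\sum_x\int_{1/q}^1\frac{n\beta}\theta\,d\theta\le qn^2\beta .
\]
Now partition $[n]$ into the sets $B_j=\{x:(j-1)/q<\xi_x\le j/q\}$, $1\le j\le q$, which all have the same law. By Pinsker's inequality, the distances of Lemma \ref{lift} satisfy $\E\eta_j\le\sqrt{q n^2\beta}$. Choose labels for which $\sum_j\eta_j\le q^{3/2}n\sqrt\beta$, and apply that lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $q=6$ and $\theta_0=1/6$, and let $a$ be given by Proposition \ref{decay}. Fix an integer $J$ with $(J-4)a/5>6$. Suppose first that $n$ is large and that $(0,T]$ contains $8J$ disjoint rounds. Split $(0,T]$ into eight segments, each a union of $J$ consecutive $(1/n,2)$-windows. Then $\nu_T$ is the convolution of the laws $\nu^{(1)},\ldots,\nu^{(8)}$ of the segments.

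For each segment we have $r\le n^{-a/5}$, so Proposition \ref{decay} allows us to take $\beta=n^{-6}$ in Proposition \ref{expose}. We obtain measures $\nu^{(i)\prime}\le\nu^{(i)}$ of mass $1-O(n^{-2})$ with
\[
\|\widehat{\nu^{(i)\prime}}(\lambda)\|_{\HS}^2\le Cd_\lambda^{-1/2}.
\]
The transform of $\nu^{(i)}$ at the sign representation vanishes, since each step uses a fair coin. Hence the transform of $\nu^{(i)\prime}$ there is $O(n^{-2})$.

Let $\nu'\le\nu_T$ be the convolution of the eight truncated measures. Its mass is $1-O(n^{-2})$. By \eqref{planch} and \eqref{zeta},
\[
\|\nu'-\mu\|_1^2\le O(n^{-4})+C\sum_{\lambda:\,d_\lambda>1}d_\lambda^{1-4}=O(n^{-3}).
\]
Thus $\|\nu_T-\mu\|_{T.V.}=O(n^{-3/2})$, which is at most $1/n$ once $n$ exceeds a universal constant.

It remains to treat bounded $n$. The pairs used in a round form a connected graph, so their transpositions generate $S_n$. Suppose that $\nu_t\ge\epsilon$ on a nonempty set $\mathcal A\subsetneq S_n$. A step with $\tau\mathcal A=\mathcal A$ preserves this bound. A step with $\tau\mathcal A\ne\mathcal A$ gives the bound $\epsilon/2$ on the larger set $\mathcal A\cup\tau\mathcal A$, and every round contains such a step. After $n!$ rounds, every permutation therefore has probability at least $2^{-n!}$. By Doeblin's argument, a number of rounds depending only on $n$ brings the distance below $1/n$. We enlarge $C_0$ accordingly. \qed

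\subsection{Proof of Theorem \ref{cutoff}, part (b)}

To keep the sharp constant we can use Proposition \ref{expose} only once. The remaining contraction comes from a short final segment, through the following exponential form of the detectability lemma of \cite{AALV,AAV}. Its proof is in \S\ref{appDL}.

\begin{lemma}\label{DL}
Let $g\ge1$, and let $h_1,\ldots,h_m$ be orthogonal projections on a finite-dimensional Hilbert space, each of which commutes with all but at most $g$ of the others. If $\sum_jh_j\succeq EI$ with $E\ge0$, then
\[
\|(I-h_m)\cdots(I-h_1)\|\le e^{-c_gE},
\]
where $c_g>0$ depends only on $g$.
\end{lemma}

For an edge $e$ of $G$, let $h_e=(I-\pi_\lambda(\tau_e))/2$, where $\tau_e$ transposes the endpoints of $e$. The Fourier transform of a sweep is the ordered product of the operators $I-h_e$.

We bound $\sum_eh_e$ from below by the comparison method of \cite{DSC93}. Join each pair of vertices by a path that corrects the coordinates one at a time. Each path has length at most $dL$, and each edge lies on at most $CnL$ paths. The transposition of the two endpoints is a word in the edges of the path that uses each edge at most twice. By Cauchy--Schwarz,
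\[
\sum_{x<y}\big(I-\pi_\lambda((x\,y))\big)\preceq CnL^2\sum_eh_e .
\]
The left side is the scalar $\binom n2-\sum_{(i,j)\in\lambda}(j-i)$; see \cite{DS}. The sum of contents is at most $\sum_i\lambda_i(\lambda_i-1)/2\le n(\lambda_1-1)/2$, so this scalar is at least $nk/2$, where $k=n-\lambda_1$. Lemmas \ref{DL} and \ref{scan}(b) now give a constant $c_1=c_1(d)>0$ such that
\begin{equation}\label{sweep}
\|\widehat{\nu}_{\rm sweep}(\lambda)\|\le e^{-c_1\gamma k}.
\end{equation}

Fix $\delta\in(0,1)$ and an integer $q\ge\max\{2,\,3/(c_1\delta)\}$. Let $a$ be given by Proposition \ref{decay} for $\theta_0=1/q$. Choose $0<\alpha<\min\{a/8,\delta/6\}$, and set $J=\lceil1/(2\alpha)\rceil+5$. We run the shuffle in two segments.

The first segment consists of $J$ intervals of $\lceil\alpha\gamma^{-1}\log n\rceil$ sweeps. By Lemma \ref{scan}, each interval is a $(\rho,K)$-window with $K=O(1)$ and $\rho=n^{-\alpha+o(1)}$. Thus $\kappa=n^{-1+o(1)}$ and $r=n^{-2\alpha+o(1)}$, and Proposition \ref{decay} allows us to take $\beta=n^{-2-2\alpha+o(1)}$. By Proposition \ref{expose}, the law of this segment dominates a measure $\nu'$ of mass $1-o(1)$ that satisfies \eqref{fourier}.

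The second segment consists of $\lceil\delta\gamma^{-1}\log n\rceil$ sweeps. Call its law $\nu''$. We have $d_\lambda\le n^k$, and there are at most $2^k$ partitions with $n-\lambda_1=k$. By \eqref{planch}, \eqref{fourier} and \eqref{sweep},
\[
\|\nu''*\nu'-\mu\|_1^2\le o(1)+Cq\sum_{k\ge1}2^kn^{3k/q}n^{-2c_1\delta k}
\le o(1)+Cq\sum_{k\ge1}(2n^{-c_1\delta})^k=o(1).
\]
The two segments together take at most $(\frac12+2\delta)\gamma^{-1}\log n+O(1)$ sweeps. Since $\delta$ is arbitrary, part (b) follows. \qed

\section{Applications}\label{secapp}

We begin with the conjecture of \cite{NN}, which holds for every order of the edges.

\begin{corollary}\label{path}
Every systematic scan of the path $[n]$, and in particular the scan from left to right, exhibits cutoff at $\frac{n^3}{2\pi^2}\log n$ steps.
\end{corollary}

\begin{proof}
The computation of $\gamma$ is the classical one for Gauss--Seidel iteration \cite{Young}. Represent a vector $\psi$ with zero sum by its heights $H(x)=\psi(1)+\cdots+\psi(x)$, where $H(0)=H(n)=0$. The step at $\{x,x+1\}$ replaces $H(x)$ by the average of $H(x-1)$ and $H(x+1)$. A sweep therefore acts on heights by a nonnegative matrix.

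Let $z=\cos(\pi/n)$. Choose integers $k(x)$ such that $k(x+1)-k(x)$ equals $1$ if height $x$ is updated before height $x+1$, and equals $-1$ otherwise. Updating the heights in order shows that a sweep multiplies the positive vector $H(x)=z^{k(x)}\sin(\pi x/n)$ by $z^2$. By the Perron--Frobenius theorem, $e^{-\gamma}=z^2$, so $\gamma\sim\pi^2/n^2$. A sweep has $n-1$ steps, and Theorem \ref{cutoff} applies.
\end{proof}

Theorem \ref{main} also allows the order to change from one sweep to the next.

\begin{corollary}\label{graphs}
Let $G$ be any connected graph on $n$ vertices, with maximum degree $\Delta$ and Laplacian spectral gap $\lambda_G$. Suppose that each sweep visits every edge once, in an arbitrary order that is fixed in advance and may depend on the sweep. Then the deck is within $1/n$ of uniform after $C\Delta^2\lambda_G^{-1}\log n$ sweeps, where $C$ is universal.
\end{corollary}

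\begin{proof}
By \eqref{energy} below, each sweep multiplies the squared norm of a vector with zero sum by at most $1-\lambda_G/(2\Delta^2)$. Hence any $\lceil4\Delta^2\lambda_G^{-1}\log n\rceil$ consecutive sweeps form a round.
\end{proof}

On a bounded-degree expander this gives $O(n\log n)$ steps. That order is optimal, since $T$ steps produce at most $2^T$ permutations.

We end with the two special cases mentioned in the introduction. A Thorp shuffle of an even number $n$ of cards consists of $n/2$ steps and a fixed rearrangement. It moves the card at $x\in\mathbb Z_n$ to $2x$ or $2x+1$. After $t$ shuffles, all single-card transition probabilities are within $2^{-t}$ of $1/n$. So $\lceil2\log_2n\rceil$ shuffles form a round, and the deck mixes in $O(\log n)$ shuffles for every even $n$.

For the interchange process with rates $w_e$ and spectral gap $\lambda$, toss fair coins at the rings of Poisson clocks of rates $2w_e$, and condition on the clocks. The resulting single-card matrix is that of the averaging process \cite{AL}. For $\psi$ with zero sum, the derivative of $\E\|\psi P_{0,t}\|^2$ is at most $-\lambda\,\E\|\psi P_{0,t}\|^2$, so $\E\|P_{0,t}-\Pi\|_{\HS}^2\le ne^{-\lambda t}$. An interval of length $5\lambda^{-1}\log n$ is therefore a round with probability at least $1-n^{-2}$, and the mixing time is $O(\lambda^{-1}\log n)$.

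\section{Appendix}

\subsection{One card under a scan: proof of Lemma \ref{scan}}\label{appscan}

Let $\mathcal E(\psi)=\sum_{\{x,y\}}(\psi(x)-\psi(y))^2$, where the sum is over the edges. On any graph of maximum degree $\Delta$, one sweep satisfies
\begin{equation}\label{energy}
\|\psi\|^2-\|\psi P\|^2\ge\frac{\mathcal E(\psi)}{2\Delta^2}.
\end{equation}
To see this, let $e_j=(\delta_{x_j}-\delta_{y_j})/\sqrt2$, and let $a_j$ be the inner product of $e_j$ with the vector just before step $j$. That step subtracts $a_je_j$. Hence the left side of \eqref{energy} equals $\sum_ja_j^2$, and
\[
\langle\psi,e_j\rangle=a_j+\sum_{i<j}a_i\langle e_i,e_j\rangle .
\]
The absolute row and column sums of this triangular system are at most $\Delta$. So $\mathcal E(\psi)=2\sum_j\langle\psi,e_j\rangle^2\le2\Delta^2\sum_ja_j^2$, which is \eqref{energy}.

\medskip\noindent\emph{Part (a).} Boxes and tori satisfy the Nash inequality \cite{DSC96}
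\[
\|\psi\|^{2+4/d}\le C\big(\mathcal E(\psi)+L^{-2}\|\psi\|^2\big)\|\psi\|_1^{4/d}.
\]
Together with \eqref{energy}, it shows that the non-increasing sequence $v_t=\|\delta_xP^t\|^2$ satisfies $v_{t+1}\le v_t-cv_t^{1+2/d}$ as long as $v_t\ge C/n$. This gives the bound for rows. The bound for columns follows because $P^*$ is the sweep in the reverse order.

\medskip\noindent\emph{Part (b).} The lower bound follows from \eqref{energy} and the Poincar\'e inequality on $G$. The upper bound needs an argument, since $P$ may not be normal. We will show that a suitable power of $P$ has trace at least $2$.

Let $m$ be a large constant, and put $\ell=\lfloor L/m\rfloor$ and $s=\ell^2$. The graph $G$ contains $m^d$ disjoint cubes $Q$ of side $\ell$. Let $P_Q$ be the principal submatrix of $P$ indexed by $Q$, and let $\varrho_Q$ be its Perron eigenvalue. Take $\phi\ge0$ supported in $Q$ with $\|\phi\|=1$ and $\mathcal E(\phi)\le C/s$.

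Consider a modified card which, when it is at $x$ or $y$ and the step is $\{x,y\}$, moves to $x$ or $y$ with probabilities proportional to $\phi(x)^2$ and $\phi(y)^2$. Started from $\phi^2$, it keeps this law and never leaves $Q$. The relative entropy of this step with respect to the fair one is on average at most
\[
\frac{(\phi(x)^2-\phi(y)^2)^2}{\phi(x)^2+\phi(y)^2}\le2(\phi(x)-\phi(y))^2 .
\]
By Jensen's inequality, the original card started from $\phi^2$ stays in $Q$ for $t$ sweeps with probability at least $e^{-2t\mathcal E(\phi)}$. Letting $t\to\infty$ gives $\varrho_Q\ge e^{-C/s}$.

Let $z_i$ be the eigenvalues of $(P_Q/\varrho_Q)^{2s}$. They lie in the closed unit disc, and one of them equals $1$. Schur's inequality and part (a) give
\[
\sum_i|z_i|\le\varrho_Q^{-2s}\|P_Q^s\|_{\HS}^2\le C_1,
\]
where $C_1$ depends only on $d$. The traces $\omega_j=\sum_iz_i^j$ thus lie in $[0,C_1]$. Since $\re\frac z{1-z}\ge-|z|$ for $|z|<1$, we have for $0<v<1$
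\[
\sum_{j\ge1}v^j\omega_j=\sum_i\re\frac{vz_i}{1-vz_i}\ge\frac v{1-v}-C_1 .
\]
Fix $v$ such that the right side is at least $2$. Then $\sum_{j\le J_0}\omega_j\ge1$ for some $J_0$ that depends only on $d$. Consequently $\sum_{j\le J_0}\tr P_Q^{2js}\ge c_0$, with $c_0>0$ independent of $m$.

Since $P$ is nonnegative, summing over the cubes gives $\sum_{j\le J_0}\tr P^{2js}\ge c_0m^d$. Fix $m$ with $c_0m^d\ge2J_0$. Then $\tr P^{2js}\ge2$ for some $j\ge1$. The eigenvalues $\zeta_i$ of $P-\Pi$ therefore satisfy
\[
1\le\sum_i|\zeta_i|^{2s}\le e^{-\gamma s}\sum_i|\zeta_i|^{2\lfloor s/2\rfloor}\le e^{-\gamma s}\|P^{\lfloor s/2\rfloor}\|_{\HS}^2\le Cm^de^{-\gamma s}.
\]
Hence $\gamma\le C/L^2$.

\medskip\noindent\emph{Part (c).} Let $A=(P-\Pi)^{L^2}$. By (a) and (b), its Hilbert--Schmidt norm is at most a constant $C_2$, and its spectral radius $\varrho=e^{-\gamma L^2}$ lies in a fixed compact subset of $(0,1)$. Put $A$ in upper triangular form in an orthonormal basis.

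Given an integer $m$, split the columns greedily into at most $2m+1$ consecutive groups, each of which is a single column or has total squared norm at most $C_2^2/m$. Write $A=A'+A''$, where $A'$ is the block diagonal part. Then $\|A'\|\le\varrho+C_2/\sqrt m$ and $\|A''\|\le C_2$. A product of these two matrices vanishes if it has more than $2m$ factors $A''$. Therefore
\[
\|A^j\|\le C(m)\,j^{2m}\big(\varrho+C_2/\sqrt m\big)^j\qquad(j\ge1).
\]
Choose $m$ such that $\varrho+C_2/\sqrt m\le\varrho^{1-\delta/2}$. This proves (c) for multiples of $L^2$, and the general case follows because $\|P^t-\Pi\|$ is non-increasing. \qed

\subsection{Products of projections: proof of Lemma \ref{DL}}\label{appDL}

Let $F_j(z)=I-h_j+zh_j$ and $F(z)=F_m(z)\cdots F_1(z)$. Then $\|F(z)\|\le1$ for $|z|\le1$, and we wish to bound $\|F(0)\|$. We first consider $z=e^{-s}$ with $0\le s\le s_0:=1/(9g^2)$. We have
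\[
\frac{d}{ds}F=-\Big(\sum_j\widetilde h_j\Big)F,\qquad
\widetilde h_j=(1+\Delta_m)\cdots(1+\Delta_{j+1})h_j,
\]
where $\Delta_iX=F_iXF_i^{-1}-X$. The operator $\Delta_iX$ is a linear combination of $h_iX$, $Xh_i$ and $h_iXh_i$. The sum of the absolute values of the coefficients is at most $e^{2s}-1\le3s$. Also, $\Delta_iX=0$ if $X$ commutes with $h_i$.

Expanding, $\widetilde h_j-h_j$ is the sum of the terms $\Delta_{i_k}\cdots\Delta_{i_1}h_j$ over $k\ge1$ and $j<i_1<\cdots<i_k$. Such a term vanishes unless $\mathcal C=\{j,i_1,\ldots,i_k\}$ is connected in the graph that joins non-commuting projections. It is a combination of nonempty words in the $h_i$, $i\in\mathcal C$, with total absolute coefficient at most $(3s)^k$. Looking at the first and last letters of each word, we get for every vector $v$
\[
|\langle v,(\Delta_{i_k}\cdots\Delta_{i_1}h_j)v\rangle|\le(3s)^k\sum_{i\in\mathcal C}\|h_iv\|^2 .
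\]
A given index lies in at most $g^{2k}$ connected sets of size $k+1$. Hence
\[
\re\Big\langle v,\sum_j\widetilde h_jv\Big\rangle\ge\Big(1-\sum_{k\ge1}(3sg^2)^k\Big)\sum_i\|h_iv\|^2\ge\frac E2\|v\|^2 .
\]
It follows that $\|F(e^{-s})\|\le e^{-sE/2}$ for $s\le s_0$.

The function $\log\|F(z)\|$ is subharmonic. It is at most $0$ on the unit disc, and at most $-s_0E/4$ on the segment $[e^{-s_0},e^{-s_0/2}]$. Let $\omega>0$ be the harmonic measure of this segment, seen from $0$, in the disc with the segment removed. It depends only on $g$, and the maximum principle gives $\log\|F(0)\|\le-\omega s_0E/4$. \qed

\end{document}
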